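# The sharp asymptotic constant in the Akemann–Anderson problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akemann and Anderson conjectured that every projection $p\in M_n(\mathbb C)$ with diagonal entries at most $\delta$ admits a diagonal symmetry $s$ with $\|psp\|\le2\delta$. Weaver disproved this. We show that the optimal bound is $(2+o(1))\sqrt\delta$ as $\delta\to0$. The proof extends to Hermitian matrices of small trace norm. In particular, every graph of maximum degree $d$ has a signing of norm at most $2\sqrt d+O(d^{1/3})$, so the Bilu–Linial conjecture holds asymptotically.

## 1. Introduction

For a projection $p\in M_n(\mathbb C)$, let $\delta_p$ be its largest diagonal entry. Put
$$D(\delta)=\sup_{n,\ p:\ \delta_p\le\delta}\ \min_s\|psp\|,$$
where $s$ ranges over the diagonal matrices with entries $\pm1$.

### Previous results

Akemann and Anderson [1] conjectured that $D(\delta)\le2\delta$. Weaver [20] gave explicit counterexamples with a lower bound of order $\delta^{3/4}$, and announced examples of order $\delta^{1/2}$.

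In solving the Kadison–Singer problem, Marcus, Spielman and Srivastava [17] proved $D(\delta)\le\sqrt{8\delta}+2\delta$. Bownik, Casazza, Marcus and Speegle [8] improved this to $\sqrt{8\delta(1-2\delta)}$ for $\delta\le1/4$. For signed sums of rank-one matrices, with $\sigma$ as in Theorem 2 below, Kyng, Luh and Song [12] proved the bound $4\sigma$, and Xie, Xu and Zhu [15] proved $3\sigma$.

The best bounds I know of were announced by Song and Yue [18]; I quote them as reported in [19]. They show that the least $c$ with $D(\delta)\le c\sqrt\delta$ for all $\delta$ satisfies
$$2\le c\le2.176.$$

### New results

We close this gap as $\delta\to0$.

**Theorem 1.** For $0<\delta\le1/7$,
$$2\sqrt{\delta(1-\delta)}\ \le\ D(\delta)\ \le\ 2\sqrt\delta+100\,\delta^{3/4}.$$
The upper bound holds for all $\delta>0$. In particular, $\lim_{\delta\to0}D(\delta)/\sqrt\delta=2$.

The upper bound is the new part. The constant $2$ as a lower bound is due to [18]. Section 4 gives explicit examples attaining it, so that both halves of the theorem are proved here. The error term is not optimized, and we do not decide whether $D(\delta)\le2\sqrt\delta$ for every $\delta$.

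The upper bound follows from the next theorem with $v_i=pe_i$. In that case $psp=\sum s_iv_iv_i^*$, $R\le\delta$ and $\sigma^2\le\delta$.

**Theorem 2.** Let $v_1,\dots,v_N\in\mathbb C^n$, and put $\sigma^2=\|\sum_i(v_iv_i^*)^2\|$ and $R=\max_i\|v_i\|^2$. There are signs $s_i=\pm1$ with
$$\Big\|\sum_is_iv_iv_i^*\Big\|\le2\sigma+100\sqrt{\sigma R}.$$

The method works in any rank.

**Theorem 3.** Let $A_1,\dots,A_N$ be Hermitian matrices of rank at most $k$, and put
$$\sigma^2=\Big\|\sum_iA_i^2\Big\|,\qquad \tau^2=\Big\|\sum_i(\operatorname{tr}|A_i|)\,|A_i|\Big\|,\qquad R=\max_i\operatorname{tr}|A_i|.$$

(a) For each $0<\varepsilon\le1$ there are signs with
$$\Big\|\sum_is_iA_i\Big\|\le2\sqrt{\sigma^2+8\varepsilon\tau^2}+6000\,R\,\varepsilon^{-2}\sqrt{\min(k,1/\varepsilon)}.$$

(b) Let $A_0$ be any Hermitian matrix, and let $X_{\rm free}=A_0\otimes1+\sum_{i\ge1}A_i\otimes S_i$, where the $S_i$ are free standard semicircular elements. There are signs with
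$$\Big\|A_0+\sum_{i\ge1}s_iA_i\Big\|\le\|X_{\rm free}\|+C(\tau^{5/6}R^{1/6}+R),$$
where $C$ is an absolute constant.

**Corollary 4.** Every finite simple graph of maximum degree $d$ has an edge signing whose signed adjacency matrix has norm at most $2\sqrt d+Cd^{1/3}$, where $C$ is absolute.

*Proof.* For an edge $uv$ take $A_{uv}=e_ue_v^*+e_ve_u^*$. Then $\sigma^2=d$, $\tau^2=2d$ and $R=k=2$. Apply Theorem 3(a) with $\varepsilon=d^{-1/6}$. ∎

Bilu and Linial [6] conjectured the bound $2\sqrt{d-1}$ for $d$-regular graphs. This holds for bipartite graphs [16], but fails in general for every $d\ge3$ [14, 4]. The best previous general bound I know of is Beiruty's $\sqrt{5(d-1)}$ [5]. Large trees show that the constant $2$ in Corollary 4 is optimal.

### Method and credit

We minimize a potential based on Lehner's formula for free norms [13]. Such potentials were applied to the Kadison–Singer problem by Ezeunala and Jiang [9], Kathuria [11], and Jadbabaie, Saberi and Sra [10]. The trace penalty, the concave weights, and the second variation argument with a completed square come from that work. Discarding a few large singular directions is in the spirit of Bansal, Jiang and Meka [3].

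Two further ingredients give the sharp constant.

1. While the summands are small in the metric given by the minimizer, their interaction has small Hilbert–Schmidt norm in the metric given by the Lagrange multiplier. Rounding then loses only a factor $1+O(\varepsilon)$.
2. A summand that stops being small is set aside together with its term in the potential. These saved terms later pay for rounding the set-aside summands by a known theorem with a non-sharp constant.

Throughout, $\preceq$ and $\prec$ denote the semidefinite order and its strict form. The trace norm is $\|\cdot\|_1$ and the Hilbert–Schmidt norm is $\|\cdot\|_2$.

## 2. Partial rounding

Fix $0<\varepsilon\le1$. On $[-1,1]$ define
$$\psi(x)=c\,(1-x^2)^\alpha,\qquad \alpha=\frac2{2+\varepsilon},\qquad c=(1+\varepsilon)\Big(1+\frac\varepsilon2\Big).$$
Then $1-x^2\le\psi(x)\le c\le1+2\varepsilon\le3$.

For $|x|<1$ put $\beta=\psi'/(2\sqrt\psi)$, so that $\beta^2=c\alpha^2x^2(1-x^2)^{\alpha-2}$. Since $c\alpha=1+\varepsilon$ and $2(1-\alpha)=\varepsilon\alpha$,
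$$-\tfrac12\psi''=c\alpha(1-x^2)^{\alpha-1}+2c\alpha(1-\alpha)x^2(1-x^2)^{\alpha-2}\ge1+\varepsilon+\varepsilon\beta^2.$$
Hence
$$\beta^2-\tfrac12\psi''\ge(1+\varepsilon)(1+\beta^2).\tag{1}$$

Let $A_1,\dots,A_N$ and $B$ be Hermitian $n\times n$ matrices. Fix real numbers $\kappa\ge0$, $r\ge1$ and $\gamma>0$ such that
$$\gamma(\sqrt{2r}+\sqrt\kappa)\le\frac\varepsilon{25},\qquad\text{and either }\max_i\operatorname{rank}A_i\le r\text{ or }\kappa r\ge1.\tag{2}$$
For $x\in[-1,1]^N$ and $Z\succ0$ define
$$\Phi_i(Z)=A_iZA_i+\kappa\operatorname{tr}(|A_i|Z)\,|A_i|,$$
$$F(x,Z)=Z^{-1}+\sum_i\big(x_iA_i+\psi(x_i)\Phi_i(Z)\big).$$
The linear maps $\Phi_i$ preserve positivity and are self-adjoint for the trace pairing.

**Lemma 5.** Suppose that $N\ge1$ and $F(x^0,Z^0)\prec B$ for some $x^0,Z^0$. Then there are $x$, $Z$ and an index $i$ such that $F(x,Z)\prec B$ and
$$|x_i|=1\quad\text{or}\quad\operatorname{tr}(|A_i|Z)>\gamma.$$

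*Proof.* If some $A_i=0$, set that coordinate of $x^0$ to $1$. So assume that all $A_i$ are nonzero.

**Step 1: a minimizer.** Choose $\lambda_0<0$ with $F(x^0,Z^0)\preceq B+\lambda_0I$. Then choose $\theta>0$ with $\lambda_0+\theta\operatorname{tr}Z^0<0$. Consider the problem
$$\text{minimize }\ \lambda+\theta\operatorname{tr}Z\quad\text{subject to}\quad x\in[-1,1]^N,\ \ Z\succ0,\ \ F(x,Z)\preceq B+\lambda I.$$

Put $K=\|B\|+\sum\|A_i\|$. Feasible points satisfy $0\prec Z^{-1}\preceq(K+\lambda)I$. Those with nonpositive objective therefore satisfy $-K\le\lambda\le0$, $Z\succeq I/K$ and $\theta\operatorname{tr}Z\le K$, and they form a compact set. So a minimizer $(x,M,\lambda)$ exists. It has $\lambda<0$, and thus $F(x,M)\prec B$.

Suppose, for a contradiction, that $|x_i|<1$ and $\operatorname{tr}(|A_i|M)\le\gamma$ for every $i$.

We normalize by a congruence. Replace $A_i$ and $B$ by $M^{1/2}A_iM^{1/2}$ and $M^{1/2}BM^{1/2}$, and replace the variable $Z$ by $M^{-1/2}ZM^{-1/2}$. In the definition of $\Phi_i$, replace the original $|A_i|$ by $P_i=M^{1/2}|A_i|M^{1/2}$. Keeping the same names, we now have
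$$\Phi_i(Z)=A_iZA_i+\kappa\operatorname{tr}(P_iZ)P_i,\qquad-P_i\preceq A_i\preceq P_i,\qquad0<\operatorname{tr}P_i\le\gamma.$$
Ranks are unchanged. The point $(x,I,\lambda)$ minimizes $\lambda+\theta\operatorname{tr}(MZ)$ subject to $F(x,Z)\preceq B+\lambda M$.

We can write $A_i=P_i^{1/2}T_iP_i^{1/2}$ with $\|T_i\|\le1$. In particular,
$$\|A_i\|\le\|A_i\|_2\le\|A_i\|_1\le\gamma.$$

Write $\psi_i,\psi_i',\psi_i'',\beta_i$ for the values at $x_i$, and put $\eta=\sum_i\psi_i\Phi_i$. For fixed $x$ the problem is convex in $(Z,\lambda)$, because inversion is operator convex. It is strictly feasible for large $\lambda$. Hence there is a Lagrange multiplier $\rho\succeq0$, and stationarity in $Z$ gives
$$\rho=\theta M+\eta(\rho).\tag{3}$$
Thus $\rho\succ0$, and $\eta(\rho)\preceq q\rho$ for some $q<1$. Every Hermitian matrix lies between two multiples of $\rho$, so $\eta^j\to0$. Therefore $\mathrm{id}-\eta$ is invertible on Hermitian matrices.

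Let $\mathcal H$ be the real Hilbert space of Hermitian matrices with norm
$$\|Y\|_\rho=(\operatorname{tr}\rho Y^2)^{1/2}=\|\rho^{1/2}Y\|_2.$$

**Step 2: the second variation.** Put
$$\rho_i=\Phi_i(\rho),\qquad d_i=\operatorname{tr}\rho_i=\operatorname{tr}\rho\,\Phi_i(I)>0,\qquad w_i=(1+\beta_i^2)d_i.$$
Given $h\in\mathbb R^N$, let $\xi_i=h_i/\sqrt{w_i}$.

The derivative of $F$ in $Z$ at $(x,I)$ is $\eta-\mathrm{id}$. By the implicit function theorem there is a smooth curve $Z(t)=I+tY+t^2Y_2+O(t^3)$ with $F(x+t\xi,Z(t))=F(x,I)$ for small $t$. Its derivative $Y=Y(h)$ is linear in $h$ and satisfies
$$Y=Sh+\eta(Y),\qquad\text{where}\quad Se_i=\frac{A_i+\psi_i'\Phi_i(I)}{\sqrt{w_i}}.\tag{4}$$

The function $\theta\operatorname{tr}MZ(t)+\operatorname{tr}\rho F(x+t\xi,Z(t))$ has a local minimum at $t=0$, since its second term is constant. Expand it using
$$Z(t)^{-1}=I-tY+t^2(Y^2-Y_2)+O(t^3).$$
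By (3), the terms containing $Y_2$ cancel. The coefficient of $t^2$ is nonnegative, so
$$\|Y\|_\rho^2+\sum_i\psi_i'\xi_i\operatorname{tr}(\rho_iY)+\tfrac12\sum_i\psi_i''d_i\xi_i^2\ge0.\tag{5}$$

Let $\mathcal K=M_n(\mathbb C)^{N+1}$, with slots numbered $0,\dots,N$. Regard it as a real Hilbert space with the Hilbert–Schmidt norm. By (3), the map
$$JY=\big((\theta M)^{1/2}Y,\ \sqrt{\psi_1}\,\rho_1^{1/2}Y,\ \dots,\ \sqrt{\psi_N}\,\rho_N^{1/2}Y\big)$$
is an isometry from $\mathcal H$ into $\mathcal K$.

Let $g_i\in\mathcal K$ have $\beta_i\rho_i^{1/2}$ in slot $i$ and zeros elsewhere. The $g_i$ are mutually orthogonal, and
$$\|g_i\|^2=\beta_i^2d_i,\qquad2\langle JY,g_i\rangle=\psi_i'\operatorname{tr}(\rho_iY).$$
So (5) says that
$$\Big\|JY+\sum_i\xi_ig_i\Big\|^2\ge\sum_i(\beta_i^2-\tfrac12\psi_i'')d_i\xi_i^2.$$
Define $U:\mathbb R^N\to\mathcal K$ by $Ue_i=JSe_i+g_i/\sqrt{w_i}$. By (1) and (4),
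$$\|Uh+J\eta(Y(h))\|\ge\sqrt{1+\varepsilon}\,\|h\|\qquad\text{for all }h\in\mathbb R^N.\tag{6}$$
The remaining steps show that (6) is impossible.

**Step 3: the columns of $S$ and $U$.** Put $\omega=\varepsilon/14$. By (2),
$$\sqrt{\psi_i}\,\gamma\sqrt{1+\kappa}\le\sqrt3\,\gamma(\sqrt{2r}+\sqrt\kappa)\le\omega.\tag{7}$$
We have $A_i^2\preceq\Phi_i(I)\preceq(1+\kappa)\gamma^2I$. It follows that $\|A_i\|_\rho^2\le d_i$ and
$$\|\psi_i'\Phi_i(I)\|_\rho\le2|\beta_i|\sqrt{\psi_i}\,\sqrt{(1+\kappa)\gamma^2d_i}\le2\omega\sqrt{w_i}.$$
Also $|\operatorname{tr}\rho_iA_i|\le\gamma d_i$, so
$$\|JA_i+g_i\|^2\le d_i+2|\beta_i|\omega d_i+\beta_i^2d_i\le(1+\omega)w_i.$$
The triangle inequality now gives
$$\|Se_i\|_\rho\le1+2\omega,\qquad\|Ue_i\|\le1+\tfrac52\omega.\tag{8}$$

**Step 4: the map $\eta$ is small.** We claim that, as an operator on $\mathcal H$,
$$\|\eta\|_2\le\omega\sqrt N.\tag{9}$$
Write $\eta=\eta_1+\eta_2$, where
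$$\eta_1(Y)=\sum_i\psi_iA_iYA_i,\qquad\eta_2(Y)=\kappa\sum_i\psi_i\operatorname{tr}(P_iY)P_i.$$
Put $\pi_i=\operatorname{tr}\rho P_i>0$ and $y_i=\operatorname{tr}P_i$. By (3),
$$\sum_i\psi_iA_i\rho A_i\preceq\rho,\qquad\kappa\sum_i\psi_i\pi_iP_i\preceq\rho.\tag{10}$$

To estimate $\eta_1$, we find factorizations $\sqrt{\psi_i}\,\rho^{1/2}A_i=E_iC_i$ with
$$\sum_iC_i^*C_i\preceq\rho,\qquad\|E_i\|_2^2\le r.$$
They exist by (10) in both cases of (2):

- If all ranks are at most $r$, take $C_i=\sqrt{\psi_i}\,\rho^{1/2}A_i$, and let $E_i$ be the orthogonal projection onto its range.
- If $\kappa r\ge1$, take $C_i=\sqrt{\kappa\psi_i\pi_i}\,P_i^{1/2}$ and $E_i=(\kappa\pi_i)^{-1/2}\rho^{1/2}P_i^{1/2}T_i$. Then $\|E_i\|_2^2\le1/\kappa\le r$.

The map $Y\mapsto\rho^{1/2}\eta_1(Y)$ is the contraction $Y\mapsto(C_iY)_i$ from $\mathcal H$ to $M_n(\mathbb C)^N$, followed by
$$(W_i)_i\mapsto\sum_i\sqrt{\psi_i}\,E_iW_iA_i.$$
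The latter map has squared Hilbert–Schmidt norm $\sum_i\psi_i\|E_i\|_2^2\|A_i\|_2^2$ over $\mathbb C$, and twice that over $\mathbb R$. Hence
$$\|\eta_1\|_2^2\le6r\gamma^2N.$$

For $\eta_2$, Cauchy–Schwarz gives $(\operatorname{tr}P_iY)^2\le y_i\operatorname{tr}P_iY^2$. By (10), the map
$$Y\mapsto\big(\sqrt{\kappa\psi_i\pi_i/y_i}\,\operatorname{tr}P_iY\big)_i$$
is therefore a contraction from $\mathcal H$ to $\mathbb R^N$. Following it by $e_i\mapsto\sqrt{\kappa\psi_iy_i/\pi_i}\,P_i$ gives $\eta_2$. Since $\|P_i\|_\rho^2\le y_i\pi_i$,
$$\|\eta_2\|_2^2\le\sum_i\kappa\psi_iy_i^2\le3\kappa\gamma^2N.$$
These two estimates and (7) prove (9).

**Step 5: counting singular values.** Let $\mathcal H_0\subseteq\mathcal H$ be spanned by the right singular vectors of $\eta$ with singular value greater than $1/2$. By (9), $\dim\mathcal H_0\le4\omega^2N$. Hence
$$V=\{h\in\mathbb R^N:Y(h)\perp\mathcal H_0\}$$
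has dimension at least $(1-4\omega^2)N$.

For $h\in V$ we have $\|\eta(Y(h))\|_\rho\le\frac12\|Y(h)\|_\rho$. So (4) gives $\|Y(h)\|_\rho\le2\|Sh\|_\rho$. By (8), the linear map $Y|_V$ satisfies
$$\|Y|_V\|_2\le2\|S\|_2\le2(1+2\omega)\sqrt N.$$

By (6), all $\dim V$ singular values of $(U+J\eta Y)|_V$ are at least $\sqrt{1+\varepsilon}$. The trace norm of $U$ is at most the sum of its column norms. Therefore
$$\sqrt{1+\varepsilon}\,(1-4\omega^2)N\le\|U\|_1+\|\eta\|_2\,\|Y|_V\|_2\le\big(1+\tfrac92\omega+4\omega^2\big)N.$$
Now $\sqrt{1+\varepsilon}\ge1+0.41\varepsilon$ and $4\omega^2\le0.021\varepsilon$. The left side is thus at least $(1+0.38\varepsilon)N$, while the right side is at most $(1+0.35\varepsilon)N$. This contradiction proves the lemma. ∎

**Proposition 6.** Assume (2), and suppose that $F(x^0,Z^0)\prec B$ for some $x^0,Z^0$. Then there are $x\in[-1,1]^N$ and $Z_1,\dots,Z_N\succ0$ such that
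$$\sum_i\big(x_iA_i+\psi(x_i)\Phi_i(Z_i)\big)\prec B,$$
and for each $i$, either $|x_i|=1$ or $\operatorname{tr}(|A_i|Z_i)>\gamma$.

*Proof.* We use induction on $N$. For $N=0$ we have $0\prec(Z^0)^{-1}\prec B$.

For $N\ge1$, take $x,Z,i$ from Lemma 5. Fix this value of $x_i$ and put $Z_i=Z$. The other $N-1$ matrices satisfy the hypothesis with $B$ replaced by $B-x_iA_i-\psi(x_i)\Phi_i(Z_i)$. Apply the induction hypothesis to them. ∎

## 3. Completing the rounding

We use the following theorem of Bownik [7, Theorem 1.2]. Its rank-one case is due to Kyng, Luh and Song [12], and that case suffices for Theorems 1 and 2.

**Theorem A.** Let $Q_1,\dots,Q_N\succeq0$, and let $\zeta_1,\dots,\zeta_N$ be independent real random variables taking finitely many values. Put
$$v^2=\max\Big(\max_i\operatorname{Var}(\zeta_i)(\operatorname{tr}Q_i)^2,\ \Big\|\sum_i\operatorname{Var}(\zeta_i)(\operatorname{tr}Q_i)Q_i\Big\|\Big).$$
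Then some outcome satisfies $\|\sum_i(\zeta_i-\mathbb E\zeta_i)Q_i\|\le4v$.

**Lemma 7.** Let $R>0$, and let $Q_i\succeq0$ satisfy $\operatorname{tr}Q_i\le R$. For every $z\in[-1,1]^N$ and $0<\nu\le1$ there are signs $s_i$ with $-W\preceq\sum_i(s_i-z_i)Q_i\preceq W$, where
$$W=\nu\sum_i(1-z_i^2)Q_i+\frac{16R}\nu I.$$

*Proof.* The matrices $\widetilde Q_i=W^{-1/2}Q_iW^{-1/2}$ satisfy
$$\operatorname{tr}\widetilde Q_i\le\nu/16,\qquad\sum_i(1-z_i^2)\widetilde Q_i\preceq I/\nu.$$
Apply Theorem A to them, with random signs $\zeta_i$ of mean $z_i$ and variance $1-z_i^2$. Then $v^2\le1/16$, so some outcome has $\|\sum_i(s_i-z_i)\widetilde Q_i\|\le1$. ∎

### Proof of Theorem 2

We may assume $R>0$. Put $\varepsilon=33\sqrt{R/\sigma}$. If $\varepsilon>1$, the claimed bound exceeds $4\sigma$ and follows from Theorem A. So assume $\varepsilon\le1$.

Let $Q_i=v_iv_i^*$ and $A_i=Q_i\oplus(-Q_i)$. Condition (2) holds with $r=2$, $\kappa=0$ and $\gamma=\varepsilon/50$. With $Z^0=I/(\sqrt c\,\sigma)$, the arithmetic–geometric mean inequality gives
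$$F(0,Z^0)\preceq2\sqrt c\,\sigma I\prec bI,\qquad b=(2+\tfrac32\varepsilon)\sigma.$$

Take $x$ and $Z_i$ from Proposition 6 with $B=bI$. Let $Z_i^\pm$ be the two diagonal blocks of $Z_i$, and put $y_i^\pm=v_i^*Z_i^\pm v_i\ge0$. The diagonal blocks of $A_iZ_iA_i$ are $y_i^\pm Q_i$, and $\operatorname{tr}(|A_i|Z_i)=y_i^++y_i^-$. Define
$$u_i=x_i+\psi(x_i)y_i^+,\qquad l_i=x_i-\psi(x_i)y_i^-.$$
Taking diagonal blocks in Proposition 6 gives
$$\sum_iu_iQ_i\preceq bI,\qquad\sum_il_iQ_i\succeq-bI.\tag{11}$$
Each interval $[l_i,u_i]$ contains $x_i$ and has length at least $\gamma(1-x_i^2)$.

Put $\nu=\varepsilon/102$, so that $\nu(1+\gamma)\le\gamma/2$. We claim that there are $z_i\in[-1,1]$ with
$$l_i\le z_i-\nu(1-z_i^2),\qquad z_i+\nu(1-z_i^2)\le u_i.\tag{12}$$
If $[l_i,u_i]$ contains $1$ or $-1$, take $z_i$ to be such a point. Otherwise $[l_i,u_i]\subset(-1,1)$. Choose a subinterval of length $\gamma(1-x_i^2)$ containing $x_i$, and let $z_i$ be its midpoint. Then
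$$1-z_i^2\le1-x_i^2+2|z_i-x_i|\le(1+\gamma)(1-x_i^2).$$
So $\nu(1-z_i^2)$ is at most half the length of the subinterval, which proves (12).

Apply Lemma 7 to this $z$. By (11) and (12), the resulting signs satisfy
$$\Big\|\sum_is_iQ_i\Big\|\le b+\frac{16R}\nu=2\sigma+\frac32\varepsilon\sigma+\frac{1632R}\varepsilon\le2\sigma+100\sqrt{\sigma R}.\qquad∎$$

### Proof of Theorem 3

Assume $R>0$ and fix $0<\varepsilon\le1$. Replace every $A_i$, including $A_0$, by $A_i\oplus(-A_i)$, but let $\sigma,\tau,R,k$ keep their original values. It now suffices to bound largest eigenvalues. For $i\ge1$ the new matrices have rank at most $2k$ and trace norm at most $2R$. They satisfy
$$\sum_iA_i^2\preceq\sigma^2I\preceq\tau^2I,\qquad\sum_i(\operatorname{tr}|A_i|)|A_i|\preceq2\tau^2I.$$

Condition (2) holds with
$$\kappa=\varepsilon,\qquad r=\min(2k,1/\varepsilon),\qquad\gamma=\frac\varepsilon{61\sqrt r}.$$
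Put $\nu=\kappa\gamma$. Given any $Z\succ0$, apply Proposition 6 with $B=F(0,Z)+RI$. In both of its alternatives,
$$\psi(x_i)\Phi_i(Z_i)\succeq\nu(1-x_i^2)|A_i|.$$
Hence
$$\sum_ix_iA_i+\nu\sum_i(1-x_i^2)|A_i|\preceq F(0,Z)+RI.$$

Write $A_i=A_i^+-A_i^-$ for the decomposition into positive and negative parts. Apply Lemma 7 to $Q_i=A_i^+\oplus A_i^-$ with $z=x$. The upper bound in the first block and the lower bound in the second give
$$\sum_i(s_i-x_i)A_i\preceq\nu\sum_i(1-x_i^2)|A_i|+\frac{64R}\nu I.$$
Add the last two inequalities. Using $c\le1+2\varepsilon\le3$ and $64\cdot61+1<4000$, we find that for every $Z\succ0$ there are signs with
$$\sum_is_iA_i\preceq Z^{-1}+\sum_iA_iZA_i+\big(8\varepsilon\tau^2\|Z\|+4000R\sqrt r\,\varepsilon^{-2}\big)I.\tag{13}$$

For (a), take $Z=(\sigma^2+8\varepsilon\tau^2)^{-1/2}I$ and note that $4000\sqrt2<6000$.

For (b), we use Lehner's formula [13], in the form given in [2, Lemma 2.4]. For the original matrices it states that
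$$\|X_{\rm free}\|=\max_\pm\ \inf_{Z\succ0}\lambda_{\max}\Big(\pm A_0+Z^{-1}+\sum_{i\ge1}A_iZA_i\Big).$$
Put $t=\tau\sqrt\varepsilon$. A direct sum of two near-minimizers gives $Z_0\succ0$ such that the doubled matrices satisfy
$$A_0+Z_0^{-1}+\sum_{i\ge1}A_iZ_0A_i\preceq(\|X_{\rm free}\|+t)I.$$
Use (13) with $Z=(Z_0^{-1}+tI)^{-1}$. Since $Z\preceq Z_0$, $\|Z\|\le1/t$ and $r\le1/\varepsilon$,
$$\lambda_{\max}\Big(A_0+\sum_{i\ge1}s_iA_i\Big)\le\|X_{\rm free}\|+10\tau\sqrt\varepsilon+4000R\varepsilon^{-5/2}.$$
Taking $\varepsilon=\min(1,(R/\tau)^{1/3})$ completes the proof. ∎

## 4. Explicit asymptotically extremal projections

Fix $0<a\le1/7$ and integers $m,L\ge2$. Take the rooted tree of depth $L$ in which every non-leaf has $m-1$ children. Write $o$ for the root, $|j|$ for the depth of a vertex $j$, and $j'$ for its parent.

Give each vertex $j$ its own block of coordinates $H_j=\mathbb C^m$, and let $u_j=m^{-1/2}(1,\dots,1)\in H_j$. For each non-leaf $j$, choose a real orthonormal basis $\{\varphi_k:k'=j\}$ of the orthogonal complement of $u_j$ in $H_j$. Let $p$ be the projection in $\bigoplus_jH_j$ onto the span of the orthonormal vectors
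$$f_o=u_o,\qquad f_k=\sqrt{1-a}\,u_k+\sqrt a\,\varphi_k\quad(k\ne o).$$

**Proposition 8.** This projection has $\delta_p\le a+1/m$, and every diagonal symmetry $s$ satisfies
$$\|psp\|\ge2\sqrt{a(1-a)}\,(1-1/L).$$

*Proof.* A coordinate vector $e\in H_j$ satisfies
$$\|pe\|^2\le|\langle e,u_j\rangle|^2+a\sum_{k'=j}|\langle e,\varphi_k\rangle|^2\le\frac1m+a.$$

Put $b=\sqrt{a(1-a)}$. Since $a\le1/7$, we have $2b\le1-2a$. It suffices to show that every $\lambda$ with $\|psp\|<\lambda<2b$ satisfies $\lambda>2b(1-1/L)$.

Define the real numbers $\mu_j=\langle su_j,u_j\rangle$ and $t_k=\langle su_{k'},\varphi_k\rangle$. For every non-leaf $j$,
$$\sum_{k'=j}t_k^2=1-\mu_j^2.$$
Let $q_\pm=(I\pm s)/2$. For a real vector $(z_j)$ that vanishes on the leaves, put
$$y_\pm=\sum_j(\pm1)^{|j|}z_j\,q_\pm u_j.$$
Then $\|y_+\|^2+\|y_-\|^2=\sum_jz_j^2$. Since $y_\pm=q_\pm y_\pm$ and $\|pq_\pm\|^2=\|pq_\pm p\|\le(1+\|psp\|)/2$,
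$$\sum_\pm\big(2\|py_\pm\|^2-\|y_\pm\|^2\big)\le\|psp\|\sum_jz_j^2.\tag{14}$$

For $k\ne o$,
$$\langle y_\pm,f_k\rangle=\tfrac12(\pm1)^{|k|}\big(\sqrt{1-a}\,(1\pm\mu_k)z_k+\sqrt a\,t_kz_{k'}\big).$$
Therefore
$$2\sum_\pm\langle y_\pm,f_k\rangle^2=(1-a)(1+\mu_k^2)z_k^2+2b\,t_kz_kz_{k'}+a\,t_k^2z_{k'}^2.$$
The corresponding sum at the root is $(1+\mu_o^2)z_o^2$, which is at least $(1-a)(1+\mu_o^2)z_o^2$. Summing over all vertices shows that the left side of (14) is at least
$$(1-2a)\sum_j\mu_j^2z_j^2+2b\sum_{k\ne o}t_kz_kz_{k'}.$$
Since $\|psp\|<\lambda\le1-2a$, the quadratic form
$$\lambda\sum_j(1-\mu_j^2)z_j^2-2b\sum_{k\ne o}t_kz_kz_{k'}$$
is positive definite in the variables $z_j$ with $|j|<L$.

Eliminate these variables from depth $L-1$ up to the root. The pivots $h_j$ are all positive. They equal $\lambda(1-\mu_j^2)$ at depth $L-1$, and at smaller depths
$$h_j=\lambda(1-\mu_j^2)-b^2\sum_{k'=j}\frac{t_k^2}{h_k}.$$
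Let $G_\ell$ be the largest pivot at depth $\ell$, so that $G_{L-1}\le\lambda$. For $|j|=\ell<L-1$,
$$0<h_j\le(1-\mu_j^2)\Big(\lambda-\frac{b^2}{G_{\ell+1}}\Big).$$
Both factors are therefore positive, and
$$G_\ell\le\lambda-\frac{b^2}{G_{\ell+1}}\le G_{\ell+1}-(2b-\lambda).$$
Thus $0<G_0\le\lambda-(L-1)(2b-\lambda)$, which gives $\lambda>2b(1-1/L)$. ∎

Taking $a=\delta-1/m$ and letting $m,L\to\infty$ proves the lower bound in Theorem 1. Together with Theorem 2, this completes its proof.
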